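\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\runin}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Stat}{\operatorname{Stat}}
\newcommand{\law}{\operatorname{law}}

\title[Stationary measures and tree automorphisms]{Stationary measures on
compact quotients of the automorphism group of a tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Benoist--Quint theorem fails for the automorphism group of
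the $(q+1)$-regular tree. Every finitely generated dense subgroup carries a
symmetric, finitely supported random walk whose stationary measures on each
compact quotient form the Poulsen simplex.

For Haar random generators we find the threshold for rigidity, in terms of the
entropy $h$ and the speed $\ell$ of the walk. If $h>\ell\log q$, Haar measure
is the only stationary measure. If $h<\ell\log q$, the stationary measures form
the Poulsen simplex.
\end{abstract}

\maketitle

\section{Introduction}

Suppose $q\ge2$, and let $T$ be the tree in which every vertex has $q+1$
neighbours. Fix a vertex $o$ and write $|u|=d(o,u)$. Let $G$ denote the group
of automorphisms of $T$ which preserve both classes of the bipartition. It is
locally compact, unimodular and simple \cite{Ti}. Let $\Lambda$ be a cocompact
lattice in $G$, let $X=G/\Lambda$, and let $m_X$ be the $G$-invariant
probability measure on $X$.

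\begin{definition}
A probability measure $\mu$ on $G$ is \emph{admissible} if its support is
finite, the semigroup generated by the support is a group $\Gamma$, and
$\Gamma$ fixes no vertex, no end and no pair of ends of $T$. We say that $\mu$
\emph{generates} $\Gamma$.
\end{definition}

A probability measure $\nu$ on $X$ is \emph{$\mu$-stationary} if
$\mu*\nu=\nu$. These measures form a metrizable Choquet simplex
$\Stat_\mu(X)$, whose extreme points are the ergodic ones. Following Furstenberg
\cite{Fu}, the action is called \emph{stiff} if every stationary measure is
$\Gamma$-invariant. If $\Gamma$ is dense in $G$, its action on $X$ is minimal
and $m_X$ is its only invariant measure. In that case stiffness means that
$\Stat_\mu(X)=\{m_X\}$.

For linear groups stiffness is the rule. It was proved for tori by Bourgain,
Furman, Lindenstrauss and Mozes \cite{BFLM} and for quotients of real and
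$p$-adic Lie groups by Benoist and Quint \cite{BQ1}, \cite{BQ2}. In particular,
$PSL(2,\mathbb{Q}_p)$ acts on the $(p+1)$-regular tree, and if it is put in
place of $G$, then every finitely supported measure generating a dense subgroup
has $m_X$ as its only stationary measure.

Other parts of homogeneous dynamics are known to extend from
$PSL(2,\mathbb{Q}_p)$ to the non-linear group $G$. The Howe--Moore theorem does
\cite{LM}. Ciobotaru, Finkelshtein and Sert \cite{CFS} classified the
probability measures invariant under a horospherical subgroup, and extended
Furstenberg's unique ergodicity theorem and Hedlund's theorem. In this paper we
ask whether the Benoist--Quint theorem extends as well. We have not found the
question in print, and we know of no earlier result on it in either direction.

\subsection{The main theorems}
Up to affine homeomorphism, there is exactly one metrizable Choquet simplex
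which has more than one point and whose extreme points are dense \cite{LOS}. It
is called the \emph{Poulsen simplex}. It has uncountably many extreme points.

\begin{theorem}\label{thm:fail}
Every finitely generated dense subgroup of $G$ is generated by a symmetric
admissible measure $\mu$ such that, for every cocompact lattice $\Lambda$,
$\Stat_\mu(G/\Lambda)$ is the Poulsen simplex. In particular there are
uncountably many ergodic stationary measures which are not invariant.
\end{theorem}

To say when this happens we need three numbers. Let $\gamma_1,\gamma_2,\dots$ be
independent, with each $\gamma_i^{-1}$ of law $\mu$, and let
$w_n=\gamma_1\cdots\gamma_n$. Almost surely $w_no$ converges to an end $\xi$ of
$T$. With $H$ denoting Shannon entropy and $I$ mutual information, let
\[
h=\lim_{n\to\infty}\frac{H(w_n)}{n},\qquad
\ell=\lim_{n\to\infty}\frac{\E|w_no|}{n},\qquad
h_\partial=I(\gamma_1;\xi).
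\]
These are the entropy of the walk, its speed, and the Furstenberg entropy of the
law of $\xi$. One always has $h_\partial\le\min(h,\ell\log q)$, see
Lemma~\ref{lem:entropy}.

\begin{theorem}\label{thm:dichotomy}
Let $\mu$ be admissible and let $\Lambda$ be a cocompact lattice.
\begin{itemize}
\item[(a)] $\Stat_\mu(X)$ is either $\{m_X\}$ or the Poulsen simplex.
\item[(b)] If $h_\partial<\ell\log q$, and in particular if $h<\ell\log q$, it is
the Poulsen simplex.
\end{itemize}
\end{theorem}

\runin{Random generators.}
Let $\F$ be the free group of rank $d\ge2$, and give $\Hom(\F,G)=G^d$ its Haar
measure. Ab\'ert and Glasner \cite{AG1} proved that almost every
$\rho\in\Hom(\F,G)$ is injective, with image bounded, discrete or dense. They
also showed that the image is almost surely dense if one generator goes to an
elliptic element and another to a hyperbolic one. For random generators the
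constant in Theorem~\ref{thm:dichotomy}(b) is sharp.

\begin{theorem}\label{thm:generic}
Let $\mu$ be a finitely supported probability measure on $\F$ whose support
generates $\F$ as a semigroup. For almost every $\rho\in\Hom(\F,G)$ with
unbounded image, the measure $\rho_*\mu$ is admissible, and the following hold
for every cocompact lattice $\Lambda$.
\begin{itemize}
\item[(a)] If $h>\ell\log q$, then $(\rho_*\mu)^{*n}*\delta_x\to m_X$ uniformly in
$x\in X$. In particular $m_X$ is the only stationary measure.
\item[(b)] If $h<\ell\log q$, then the stationary measures form the Poulsen
simplex.
\item[(c)] $h_\partial=\min(h,\ell\log q)$.
\end{itemize}
\end{theorem}

We do not decide whether the stationary measure is unique when $h=\ell\log q$.
Part (c) is the analogue of the dimension formula of Hochman and Solomyak for
$SL(2,\mathbb{R})$ \cite{HS}. By the entropy criterion \cite{KV}, it shows that
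$\partial T$ is the Poisson boundary of $(w_n)$ exactly when $h\le\ell\log q$.

Both regimes occur for the same group. So, in contrast to the linear case,
stiffness is not determined by the support of the measure.

\begin{corollary}\label{cor:both}
For almost every $\rho$ with dense image, $\rho(\F)$ is generated by two
symmetric admissible measures with the same support, such that the action on
every $G/\Lambda$ is stiff for the first and not for the second.
\end{corollary}

\runin{An exceptional group.}
Corollary~\ref{cor:both} does not extend to all dense subgroups. Let $X$ be the
space of all ways to order cyclically the edges at each vertex of $T$. This is
$G/\Lambda$, where $\Lambda$ is the stabilizer of some $x_0\in X$. Let $\Gamma$
consist of the $g$ for which $gx_0$ and $x_0$ differ at finitely many vertices.
This group is finitely generated and dense, see Le Boudec \cite{LB}.

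Let $g_1,g_2,\dots$ be independent with any admissible law on $\Gamma$. Then
$g_1\cdots g_no\to\infty$, and so $g_1\cdots g_nx_0$ converges almost surely. The
law of the limit is stationary. It is not $m_X$, for otherwise the limit would be
independent of $g_1,\dots,g_n$ for every $n$.

\runin{Related work.}
Bowen, Hartman and Tamuz \cite{BHT} found the Poulsen simplex among the
stationary measures on Bernoulli shifts of countable groups. Those actions,
unlike ours, are neither minimal nor uniquely ergodic. Boundaries of special
random walks on dense subgroups of totally disconnected groups are studied in
\cite{BHO}.

\section{Outline of the paper}

\subsection{Notes on the proofs}
After passing to a subgroup of finite index in $\Lambda$, a point of $X$ is a
covering map from $T$ to a finite graph. The random walk on $X$ records this
covering as seen by an observer who stands at $w_no$ and carries a frame, namely
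the restriction of $w_n$ to a ball. The outcome depends on whether the position
of the observer says anything about the frame. There are four steps.

\runin{Step 1.}
If $h_\partial<\ell\log q$, then at a positive proportion of the vertices on its
way the observer prefers one branch to the others. A covering can be chosen
freely at each vertex, so it can be adapted to these preferences. This gives a
stationary measure other than $m_X$ (\S\ref{sec:coverings}). This freedom is
absent in $PSL(2,\mathbb{Q}_p)$.

\runin{Step 2.}
Two coverings can be pasted together along alternating annuli in $T$. This makes
the ergodic measures dense (\S\ref{sec:dense}). The model is Sigmund's argument
for systems with specification \cite{Si}.

\runin{Step 3.}
Suppose that, given the position, the frame becomes invariant under the
automorphisms which fix the way back to $o$. Then the walk equidistributes
(\S\ref{sec:frames}). As in \cite{BQ1}, the aim is extra invariance in a
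horospherical direction. Once that is known, we conclude by mixing, as in
\cite{CFS}.

\runin{Step 4.}
We obtain this invariance for random generators when $h_\partial<h$
(\S\ref{sec:resampling}). An entropy argument in the style of \cite{KV} shows
that, given the position $v$, the frame is almost independent of the first letter
of the word $w_n\in\F$. If $h_\partial<h$, words with different first letters do
reach the same position. We then alter one generator near $v$ only. This
preserves Haar measure, turns the frames of the words which begin with that
generator, and leaves the other frames alone. The two families of frames can
agree both before and after the change only if their law is invariant.

The independence of distant parts of a random tree automorphism is also the main
tool in \cite{AV} and \cite{AG1}. A similar use of independent perturbations
appears in the dimension theory of random attractors \cite{JPS}.

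\subsection{Notation}
For $u,u'\in T\cup\partial T$, let $(u|u')$ be the length of the common part of
the geodesics from $o$ to $u$ and to $u'$. The \emph{shadow} $\Sh(u)$ consists of
the vertices and ends $u'$ with $u\in[o,u']$. If $|u|\ge r$, then $u^{(r)}$ is the
vertex of $[o,u]$ at distance $r$ from $u$. For an end $\zeta$, we write $\zeta_m$
for the vertex of $[o,\zeta)$ at distance $m$ from $o$.

Let $K_r$ be the pointwise stabilizer of the ball $B(o,r)$. An \emph{$r$-frame} is
a coset $gK_r$, or equivalently the restriction of $g$ to $B(o,r)$. It lies
\emph{over} the vertex $go$. At most $[K_0:K_r]$ frames lie over any vertex.
Compact groups carry their Haar probability measures.

For the walk we write
\[
v_n=w_no,\qquad \varphi_n=w_nK_r,\qquad \gamma_{\le k}=(\gamma_1,\dots,\gamma_k).
\]
Let $\sigma$ be the shift on the sequence $(\gamma_i)$, and let $C$ be the largest
value of $|\gamma_1o|$. The Markov operator $P$ on $X$ satisfies
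$P^nf(x)=\E f(w_n^{-1}x)$.

For a measure $p$ on a finite set, $\|p\|$ is its $\ell^1$ norm. We use Pinsker's
inequality in the form
\begin{equation}\label{eq:pinsker}
\E\,\|\law(A\mid B,Z)-\law(A\mid Z)\|\le\sqrt{2I(A;B\mid Z)}.
\end{equation}
A non-negative sequence \emph{tends to $0$ on average} if its Ces\`aro means tend
to $0$.

We also use the Howe--Moore theorem \cite{LM}: for $f_1,f_2\in L^2(X)$,
\begin{equation}\label{eq:HM}
\int f_1(g^{-1}x)f_2(x)\,dm_X(x)\to\int f_1\,dm_X\int f_2\,dm_X
\quad\text{as }g\to\infty\text{ in }G.
\end{equation}

\section{The walk on the tree}

In \S\S3--6 the measure $\mu$ is admissible. We start from the following standard
result, see \cite{CS} and \cite[Theorems 1.1 and 1.2]{MT}.

\begin{theorem}\label{thm:standard}
Almost surely $v_n$ converges to an end $\xi$, and $|v_n|/n\to\ell>0$. The law
$\eta$ of $\xi$ has no atoms. It is the only probability measure on $\partial T$
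which is stationary for the law of $\gamma_1$.
\end{theorem}

Let $\beta_j=\max_{|u|=j}\eta(\Sh(u))$. Since $\eta$ has no atoms, $\beta_j\to0$. Let
\[
D_n=d(v_n,[o,\xi)),\qquad l_n=|v_n|-2D_n.
\]
Thus $l_n=\lim_{m}\bigl(d(o,\xi_m)-d(v_n,\xi_m)\bigr)$ is a Busemann function. It
satisfies $l_{n+k}-l_n=l_k\circ\sigma^n$ and $|l_1|\le C$.

\begin{lemma}\label{lem:track}
\begin{itemize}
\item[(a)] Almost surely $(v_n|\xi)/n\to\ell$ and $l_n/n\to\ell$. Moreover
$\E l_1=\ell$ and $\E\,d(v_n,\xi_{\lfloor\ell n\rfloor})=o(n)$.
\item[(b)] $\Prb(D_n\ge j)\le\beta_j$ for all $n$ and $j$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $(v_i|v_{i+1})\ge|v_i|-C$, we have
$\min_{i\ge n}|v_i|-C\le(v_n|\xi)\le|v_n|$. This gives the almost sure statements
in (a), and the rest of (a) follows by bounded convergence. For (b), note that
$D_n=(w_n^{-1}o\,|\,w_n^{-1}\xi)$, and that $w_n^{-1}\xi=\xi\circ\sigma^n$ has law
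$\eta$ and is independent of $w_n$.
\end{proof}

\begin{lemma}\label{lem:entropy}
Fix $k\ge1$ and $r\ge0$.
\begin{itemize}
\item[(a)] $I(\gamma_{\le k};\varphi_n\mid v_n)\to0$ as $n\to\infty$.
\item[(b)] $I(\gamma_{\le k};v_n\mid\xi)$ tends to $0$ on average.
\item[(c)] $H(v_n)/n\to h_\partial$ and $H(\xi_m)/m\to h_\partial/\ell$. In
particular $h_\partial\le\min(h,\ell\log q)$.
\end{itemize}
\end{lemma}

\begin{proof}
Given $\gamma_{\le k}$, the triple $(\varphi_n,v_n,\xi)$ is the image under $w_k$ of a
copy of $(\varphi_{n-k},v_{n-k},\xi)$. Therefore, for $n\ge k$,
\begin{align}
I(\gamma_{\le k};\varphi_n\mid v_n)&=H(\varphi_n\mid v_n)-H(\varphi_{n-k}\mid v_{n-k}),
\label{eq:I1}\\
I(\gamma_{\le k};v_n\mid\xi)&=H(v_n\mid\xi)-H(v_{n-k}\mid\xi),\label{eq:I2}\\
I(\gamma_1;v_n)&=H(v_n)-H(v_{n-1}).\label{eq:I3}
\end{align}
By \eqref{eq:I1} the sequence $H(\varphi_n\mid v_n)$ is non-decreasing. It is bounded
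by $\log[K_0:K_r]$, so it converges, and (a) follows.

If two random vertices $u,u'$ satisfy $d(u,u')\le N$, then
\[
H(u\mid u')\le\log(N+1)+\log(q+1)\,\E\,d(u,u').
\]
By Lemma~\ref{lem:track}(a) we get
\begin{equation}\label{eq:sublinear}
H(v_n\mid\xi)=o(n),\qquad H(v_n)=H(\xi_{\lfloor\ell n\rfloor})+o(n).
\end{equation}
Summing \eqref{eq:I2} over $n$ now gives (b).

For fixed $m$, the vertex $\xi_m$ lies on $[o,v_n]$ with probability tending to $1$.
Hence
\[
\liminf_nI(\gamma_1;v_n)\ge\sup_mI(\gamma_1;\xi_m)=h_\partial.
\]
On the other hand $I(\gamma_1;v_n)\le h_\partial+I(\gamma_1;v_n\mid\xi)$. By (b) and
\eqref{eq:I3}, $H(v_n)/n\to h_\partial$. The second limit in (c) follows from
\eqref{eq:sublinear} and the monotonicity of $H(\xi_m)$. Finally
$H(v_n)\le H(w_n)$ and $H(\xi_m)\le\log((q+1)q^{m-1})$.
\end{proof}

\section{Coverings of a finite graph}\label{sec:coverings}

The lattice $\Lambda$ has a subgroup $\Lambda_0$ of finite index which acts freely on
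$T$ \cite[II.2.6]{Se}. Let $X_0=G/\Lambda_0$.

\begin{lemma}\label{lem:reduce}
If the ergodic measures are dense in $\Stat_\mu(X_0)$, they are dense in
$\Stat_\mu(X)$. If $\Stat_\mu(X_0)\ne\{m_{X_0}\}$, then $\Stat_\mu(X)\ne\{m_X\}$.
\end{lemma}

\begin{proof}
The projection $\Stat_\mu(X_0)\to\Stat_\mu(X)$ is continuous and takes ergodic
measures to ergodic measures. It is onto, since a stationary measure on $X$ can be
spread uniformly over the finite fibres. This proves the first claim.

Suppose $\nu\in\Stat_\mu(X_0)$ projects to $m_X$. Then
$\nu\le[\Lambda:\Lambda_0]\,m_{X_0}$. The density of $\nu$ is a convex combination of
its translates by the support of $\mu$. By strict convexity of the $L^2$ norm it is
$\Gamma$-invariant. Since $\Gamma$ is unbounded, the density is constant by
\eqref{eq:HM}.
\end{proof}

\runin{Standing assumption.}
Until the end of \S\ref{sec:dense}, $\Lambda$ acts freely on $T$.

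\medskip
Then $Y=\Lambda\backslash T$ is a finite connected bipartite graph of degree $q+1$,
possibly with multiple edges. We identify $X$ with the space of covering maps
$x:T\to Y$ which respect the bipartitions. The action is $gx=x\circ g^{-1}$.

A directed edge of $Y$ has $q$ \emph{successors}, namely the edges which continue it
without backtracking. A covering can be built outwards from $o$. At each vertex
$u\ne o$ one chooses an arbitrary bijection from the $q$ outgoing edges to the
successors of the image of the incoming edge.

\begin{proposition}\label{prop:bias}
If $h_\partial<\ell\log q$, then $\Stat_\mu(X)\neq\{m_X\}$.
\end{proposition}

\begin{proof}
Choose a preferred successor for each directed edge of $Y$. For $x\in X$ and a
non-backtracking path $(u^-,u,u^+)$ in $T$, let $t_x(u^-,u,u^+)$ be $1-1/q$ if
$x(uu^+)$ is the preferred successor of $x(u^-u)$, and $-1/q$ otherwise. The sum of
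$t_x$ over the $q$ choices of $u^+$ is $0$, and the stabilizer of the edge $u^-u$
permutes these choices transitively. Hence
\begin{equation}\label{eq:meanzero}
\int t_x(u^-,u,u^+)\,dm_X(x)=0.
\end{equation}

For vertices $u,u'$ and an end $\zeta$, sum $t_x$ over the interior vertices of
$[u,\zeta_m]$, and subtract the corresponding sum for $[u',\zeta_m]$. For large $m$ the
result does not depend on $m$. Call it $A_x(u,u';\zeta)$. Then
\begin{gather*}
A_x(u,u';\zeta)+A_x(u',u'';\zeta)=A_x(u,u'';\zeta),\\
A_{gx}(gu,gu';g\zeta)=A_x(u,u';\zeta),\qquad |A_x(u,u';\zeta)|\le d(u,u').
\end{gather*}
Let $f(x)=\E A_x(o,v_1;\xi)$. This depends only on the restriction of $x$ to
$B(o,C+1)$, so $f$ is continuous. By \eqref{eq:meanzero}, $\int f\,dm_X=0$.

We have $P^jf(x)=\E A_x(v_j,v_{j+1};\xi)$. With $m=\lfloor\ell n\rfloor$,
Lemma~\ref{lem:track}(a) gives
\begin{equation}\label{eq:sum}
\sum_{j=0}^{n-1}P^jf(x)=\E A_x(o,v_n;\xi)
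=\sum_{j=1}^m\E\,t_x(\xi_{j-1},\xi_j,\xi_{j+1})+o(n).
\end{equation}

Now build $x$ so that, at every $u\ne o$, an outgoing edge whose shadow has the
largest $\eta$-measure is sent to the preferred successor. Let
$p_j=\max_u\Prb(\xi_{j+1}=u\mid\xi_j)$. The $j$-th term on the right of \eqref{eq:sum}
is then $\E p_j-1/q$. Since $H(\xi_{j+1}\mid\xi_j)\ge-\E\log p_j$, Jensen's inequality
gives
\[
\frac1m\sum_{j=1}^m\E p_j\ge\exp\bigl(-H(\xi_{m+1})/m\bigr).
\]
By Lemma~\ref{lem:entropy}(c), the right side tends to $e^{-h_\partial/\ell}$. Let
$\nu$ be a limit point of $\frac1n\sum_{j<n}\mu^{*j}*\delta_x$. Then $\nu$ is
stationary, and
\[
\int f\,d\nu\ge\ell\bigl(e^{-h_\partial/\ell}-1/q\bigr)>0.
\]
So $\nu\ne m_X$.
\end{proof}

\section{Density of the ergodic measures}\label{sec:dense}

\begin{proposition}\label{prop:dense}
The ergodic measures are dense in $\Stat_\mu(X)$.
\end{proposition}

In general one cannot pass from one covering to another in a bounded number of
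levels along every ray. The next lemma does it along most rays.

\begin{lemma}\label{lem:paste}
There is $L\ge1$ with the following property. For $y,z\in X$ and $m\ge1$, there is
$z'\in X$ which agrees with $z$ on $B(o,m)$ and satisfies, for all $j\ge0$,
\[
\Prb\bigl(z'=y\text{ on }\Sh(\xi_{m+jL})\bigr)\ge1-(1-q^{-L})^j.
\]
\end{lemma}

\begin{proof}
Let $e$ be a directed edge of $T$, and let $g\in G$ translate a geodesic through $e$ by
$2$ in the direction of $e$. Let $b,b'$ be directed edges of $Y$ which start in the
same class of the bipartition as $e$. By \eqref{eq:HM}, the sets $\{x:x(e)=b\}$ and
$\{x:x(g^ne)=b'\}$ meet for all large $n$. Hence there is an even $L$ such that any
two directed edges of $Y$ starting in the same class are joined by a chain of $L$
successors.

We extend $z|_{B(o,m)}$ outwards, $L$ levels at a time. Consider an outward edge $e$
which ends on the last level constructed. If $z'(e)=y(e)$, put $z'=y$ on the whole
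shadow of $e$. If not, choose among the $q^L$ edges which lie $L$ levels beyond $e$
an edge $e'$ whose shadow has the largest $\eta$-measure. By the choice of $L$, we
can extend $z'$ over these $L$ levels so that $z'(e')=y(e')$. In each round, the total
$\eta$-measure of the shadows of the unmatched edges is multiplied by at most
$1-q^{-L}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Let $\nu_0,\nu_1$ be ergodic. We show that $(\nu_0+\nu_1)/2$ is a limit of ergodic
measures. The closure of the set of ergodic measures is then convex, and the
Krein--Milman theorem finishes the proof.

Let $f$ be a map from $X$ to the unit ball of a Euclidean space, depending only on
the restriction of $x$ to $B(o,r)$. Put $a_i=\int f\,d\nu_i$ and $a=(a_0+a_1)/2$. Fix
$\epsilon>0$. It is enough to find an ergodic $\nu'$ with
$|\int f\,d\nu'-a|=O(\epsilon)$. Here and below the implied constants depend only on
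$\mu$.

\runin{Choice of parameters.}
By the ergodic theorem there is $x_i\in X$ with
$\frac1N\sum_{n<N}\mu^{*n}*\delta_{x_i}\to\nu_i$. By the ergodic theorem and
Lemma~\ref{lem:track}(a), we can choose $k$ so that
\begin{gather}
\int\E\Bigl|\frac1k\sum_{j<k}f(w_j^{-1}x)-a_i\Bigr|\,d\nu_i(x)<\epsilon
\qquad(i=0,1),\label{eq:k1}\\
\E\,|l_k/k-\ell|<\epsilon,\qquad
\Prb(l_j>0\text{ for all }j\ge k)>1-\epsilon.\label{eq:k2}
\end{gather}
Next choose a multiple $D\ge\max(r,Ck)$ of $L$ with $\beta_D<\epsilon$ and
$(1-q^{-L})^{D/L}<\epsilon/k$. Finally choose an integer $R>7Dk/\epsilon$.

\runin{The covering $z$.}
Let $z_0=x_0$. For $i\ge1$, obtain $z_i$ from $z_{i-1}$ by Lemma~\ref{lem:paste}, with
$m=iR$ and $y=x_{i\bmod2}$. Let $z=\lim z_i$, so that $z=z_i$ on $B(o,(i+1)R)$.

Say that the interval $[iR,(i+1)R)$ \emph{fails} if $z_i$ and $x_{i\bmod2}$ do not
agree on $\Sh(\xi_{iR+D})$. This has probability less than $\epsilon/k$. Let $B$ be the
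random set of integers $j\ge0$ which lie in a failed interval or within $3D$ of
$R\mathbb{Z}$. For large $N$,
\begin{equation}\label{eq:B}
\E\,\#(B\cap[0,CN])\le3C\epsilon N/k.
\end{equation}

Call $n$ \emph{regular} if $l_n\ge0$, $l_n\notin B$ and $D_n<D$. By \eqref{eq:k2}, with
probability greater than $1-\epsilon$ we have $l_{n+j}>l_n$ for all $j\ge k$. At most
$k$ times $n$ with this property can share the same value of $l_n$. Together with
\eqref{eq:B} and Lemma~\ref{lem:track}, this shows that for large $N$ the expected
number of irregular $n<N$ is $O(\epsilon N)$.

Let $\chi(j)=\lfloor j/R\rfloor\bmod2\in\{0,1\}$, and put $\chi_n=\chi(l_n)$. Suppose
$n$ is regular and $l_n\in[iR,(i+1)R)$. Then $\chi$ is constant on $[l_n-Ck,l_n+Ck]$.
Also $B(v_n,r)$ is contained in $\Sh(\xi_{iR+D})\cap B(o,(i+1)R)$. Therefore
\begin{multline}\label{eq:split}
f(w_n^{-1}z)-a=(1-\chi_n)\bigl(f(w_n^{-1}x_0)-a_0\bigr)\\
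+\chi_n\bigl(f(w_n^{-1}x_1)-a_1\bigr)+(\chi_n-\tfrac12)(a_1-a_0).
\end{multline}

\runin{Long averages.}
For a uniformly bounded sequence $U=(U_n)$ of random vectors, let
\[
[U]_M=\limsup_{N\to\infty}\frac1N\sum_{n<N}\E\Bigl|\frac1M\sum_{j<M}U_{n+j}\Bigr|,
\qquad[U]=\limsup_{M\to\infty}[U]_M.
\]
These are seminorms. An average of length $M$ differs by $O(k/M)$ from an average of
averages of length $k$. Hence $[U]\le[U]_k$, and likewise $[U]\le[U]_1$.

Since $\chi_{n+j}=\chi_n$ for regular $n$ and $j<k$, \eqref{eq:k1} and the choice of
$x_i$ show that the first two terms on the right of \eqref{eq:split} have
$[\,\cdot\,]_k=O(\epsilon)$.

For the third term, let $\Psi$ be the bounded function on $\mathbb{Z}$ with $\Psi(0)=0$
and $\Psi(j+1)-\Psi(j)=\chi(j)-\frac12$. Put
\[
V_n=\frac{\Psi(l_{n+k})-\Psi(l_n)}{\ell k}.
\]
Then $|V_n|\le C/\ell$, and $[V]=0$ because sums of the $V_n$ telescope. For regular $n$
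we have $V_n=(\chi_n-\frac12)(l_{n+k}-l_n)/(\ell k)$. By \eqref{eq:k2},
$[(\chi_n-\frac12-V_n)_n]_1=O(\epsilon)$. Altogether,
\begin{equation}\label{eq:long}
\bigl[(f(w_n^{-1}z)-a)_n\bigr]=O(\epsilon).
\end{equation}

Let $\nu$ be a limit point of $\frac1N\sum_{n<N}\mu^{*n}*\delta_z$. It is stationary,
and by \eqref{eq:long},
\[
\limsup_{M\to\infty}\int\E\Bigl|\frac1M\sum_{j<M}f(w_j^{-1}x)-a\Bigr|\,d\nu(x)
=O(\epsilon).
\]
By the ergodic theorem, the left side is the mean of $|\int f\,d\nu'-a|$ over the
ergodic components $\nu'$ of $\nu$. So some component has the required property.
\end{proof}

\section{Frames and equidistribution}\label{sec:frames}

From now on $\Lambda$ is again an arbitrary cocompact lattice.

\runin{The groups $H_v$.}
Fix $r\ge1$. For $|v|>r$, let $H_v$ be the compact group of elements of $G$ which fix
$v$ and all vertices outside $\Sh(v^{(r)})$. It acts on the $r$-frames over $v$. On
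$B(v,r)$ it induces exactly the automorphisms which fix $[v,v^{(r)}]$ pointwise. For
$|v|\le r$, let $H_v$ be trivial.

For a measure $p$ on the frames over $v$, put $\bar p=\int_{H_v}\tau p\,d\tau$. Let
$\pi_{n,v}$ be the law of $\varphi_n$ given $v_n=v$, and define
\[
\delta_n=\|\pi_{n,v_n}-\bar\pi_{n,v_n}\|,\qquad\Delta_n(r)=\E\,\delta_n.
\]

\begin{proposition}\label{prop:criterion}
Suppose $\liminf_n\Delta_n(r)=0$ for every $r$. Then $P^nf\to\int f\,dm_X$ uniformly,
for every continuous $f$ on $X$.
\end{proposition}

For a geodesic segment $c=(c_0,c_1,\dots)$ with $c_0=o$, let $K_c$ be its pointwise
stabilizer.

\begin{lemma}\label{lem:horo}
Let $f$ be a $K_r$-invariant function on $X$, and let $D\ge1$. There is a bounded
function $\theta$, with $\theta(t)\to0$ as $t\to\infty$, such that
\[
\Bigl|\int_{K_c}f(g^{-1}uy)\,du-\int f\,dm_X\Bigr|\le\theta(|go|)
\]
for all $y\in X$, all segments $c$ of length at least $D$, and all $g\in G$ with
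$go\notin\Sh(c_D)$.
\end{lemma}

\begin{proof}
We may assume $|go|\ge D+r$. Let $c'=(c_0,\dots,c_D)$. Then $K_{c'}=K'\times K''$,
where $K'$ fixes $\Sh(c_D)$ pointwise and $K''$ fixes its complement pointwise. Also
$K_c=K'\times(K''\cap K_c)$.

The group $K''$ fixes $B(go,r)$ pointwise, so $u\mapsto f(g^{-1}uy)$ is invariant under
left multiplication by $K''$. Hence its averages over $K_c$ and over $K_{c'}$ are equal.
The latter is the average of $x\mapsto f(g^{-1}x)$ over the orbit $K_{c'}y$, with
respect to $m_X$. There are finitely many segments $c'$, and each open group $K_{c'}$
has finitely many orbits in $X$. So the lemma follows from \eqref{eq:HM}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Functions invariant under some $K_r$ are dense in $C(X)$. So assume that $f$ is
$K_r$-invariant and $|f|\le1$. Fix $D$, and let $j\ge D$ be so large that
$\Prb(v_j\in\Sh(u))\le2\beta_D$ whenever $|u|=D$. Put $R=r+Cj$.

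Let $g$ be a copy of $w_j$ which is independent of $w_n$. Then
\[
P^{n+j}f(x)=\E f(g^{-1}w_n^{-1}x).
\]
Given $g$, the function under the expectation depends only on the $R$-frame of $w_n$.
Replacing $\pi_{n,v}$ by $\bar\pi_{n,v}$ therefore changes the expectation by at most
$\Delta_n(R)$.

If $|v_n|>R$, let $c$ consist of the first $R$ edges of $[o,w_n^{-1}o]$. The groups
$w_n^{-1}H_{v_n}w_n$ and $K_c$ induce the same group on $B(o,R)$. So on this event the
replacement turns $f(g^{-1}w_n^{-1}x)$ into $\int_{K_c}f(g^{-1}uw_n^{-1}x)\,du$. Since
$g$ is independent of $c$, Lemma~\ref{lem:horo} gives
\[
\Bigl\|P^{n+j}f-\int f\,dm_X\Bigr\|_\infty
\le\Delta_n(R)+2\,\Prb(|v_n|\le R)+4\beta_D+\E\,\theta(|v_j|).
\]
The right side can be made arbitrarily small, by choosing first $D$, then $j$, and then
$n$. The norm of $P^nf-\int f\,dm_X$ is non-increasing in $n$, so it tends to $0$.
\end{proof}

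\section{The resampling argument}\label{sec:resampling}

In this section $\mu$ is a measure on $\F$ as in Theorem~\ref{thm:generic}. The
$\gamma_i$ and $w_n$ are now elements of $\F$, and
\[
v_n=\rho(w_n)o,\qquad\varphi_n=\rho(w_n)K_r.
\]
The symbols $\Prb$ and $\E$ refer to the walk, for fixed $\rho$. Let $\mathcal{S}$ be
the set of free generators of $\F$ and their inverses. We need two known results.

\begin{theorem}[Ab\'ert--Glasner \cite{AG1}, \cite{AG2}]\label{thm:AG}
For almost every $\rho$, and every $\gamma\ne1$ in $\F$, the automorphism
$\rho(\gamma)$ fixes only finitely many vertices of $T$.
\end{theorem}

\begin{theorem}[\cite{Ka}, \cite{KV}]\label{thm:poisson}
Almost surely $w_n$ converges to an infinite reduced word $\omega\in\partial\F$. This
realizes the Poisson boundary of the walk, and so $I(\gamma_1;\omega)=h$.
\end{theorem}

Let $\Omega$ be the set of $\rho$ which have unbounded image and satisfy the conclusion
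of Theorem~\ref{thm:AG}. Suppose $\rho\in\Omega$. Then $\rho$ is injective. An elliptic
element which fixes an end fixes a ray, so each $\rho(\gamma)$ with $\gamma\ne1$ fixes
at most two ends. In the stabilizer of an end all commutators are elliptic. Hence no
subgroup of index at most two in $\rho(\F)$ fixes an end, and $\rho_*\mu$ is admissible.

\begin{proposition}\label{prop:main}
For almost every $\rho\in\Omega$ with $h_\partial<h$, and for every $r$, we have
$\liminf_n\Delta_n(r)=0$.
\end{proposition}

The proof occupies the rest of this section. We fix $r\ge1$.

\subsection{The first letter}
For $s\in\mathcal{S}$, let $E^s_n$ be the event that the reduced word $w_n$ begins with
$s$, and let $E^s$ be the event that $\omega$ does. Then
$\Prb(E^s_n\triangle E^s)\to0$. Put
\[
\alpha_n^s=\Prb(E_n^s\mid v_n),\qquad\alpha^s=\Prb(E^s\mid\xi),\qquad
\Theta=\sum_{s\in\mathcal{S}}\min(\alpha^s,1-\alpha^s).
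\]

\begin{lemma}\label{lem:letter}
Let $\rho\in\Omega$ and $s\in\mathcal{S}$.
\begin{itemize}
\item[(a)] $I(1_{E_n^s};\varphi_n\mid v_n)\to0$.
\item[(b)] $\E\,|\alpha^s_n-\alpha^s|$ tends to $0$ on average.
\item[(c)] If $h_\partial<h$, then $\Prb(\Theta>0)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For every $k$,
\[
I(1_{E^s_n};\varphi_n\mid v_n)\le I(\gamma_{\le k};\varphi_n\mid v_n)
+H(1_{E^s_n}\mid\gamma_{\le k}).
\]
By Lemma~\ref{lem:entropy}(a), the right side tends to $H(1_{E^s}\mid\gamma_{\le k})$ as
$n\to\infty$. This in turn tends to $0$ as $k\to\infty$.

(b) The same argument, with Lemma~\ref{lem:entropy}(b), shows that
$I(1_{E^s};v_n\mid\xi)$ tends to $0$ on average. By \eqref{eq:pinsker}, so does
$\E\,|\Prb(E^s\mid v_n,\xi)-\alpha^s|$. Conditioning on $v_n$, so does
$\E\,|\Prb(E^s\mid v_n)-\E(\alpha^s\mid v_n)|$.

Now $\alpha^s$ is an $L^1$ limit of functions of the $\xi_m$, and $\xi_m$ lies on
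$[o,v_n]$ with probability tending to $1$. Hence $\E(\alpha^s\mid v_n)\to\alpha^s$ in
$L^1$. This proves (b).

(c) Suppose $\Theta=0$ almost surely. Then the first letter of $\omega$ is almost surely
equal to $J(\xi)$, for some Borel map $J$. The law of $(\omega,\xi)$ on
$\partial\F\times\partial T$ is stationary for the law of $\gamma_1$, and is therefore
quasi-invariant under $\F$. So almost surely, for all $\gamma\in\F$, the first letter of
$\gamma\omega$ is $J(\rho(\gamma)\xi)$. These letters determine $\omega$. Thus $\omega$
is a function of $\xi$, and $h=I(\gamma_1;\omega)\le I(\gamma_1;\xi)=h_\partial$.
\end{proof}

\subsection{Clean words}
Let $w=s_1\cdots s_L$ be a reduced word, and put $v=\rho(w)o$. The letters of $w$, applied
one at a time from the right, move $o$ to $v$ through the vertices
\[
u_i=\rho(s_{i+1}\cdots s_L)o=\rho(s_1\cdots s_i)^{-1}v,\qquad i=L,\dots,1,0.
\]

\begin{definition}
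The word $w$ is \emph{clean} for $\rho$ if $|v|>2r$ and none of $u_1,\dots,u_L$ lies in
$\Sh(v^{(2r)})$. We call $v$ its \emph{endpoint}.
\end{definition}

\begin{lemma}\label{lem:clean}
If $\rho\in\Omega$, then almost surely $w_n$ is clean for all large $n$.
\end{lemma}

\begin{proof}
We must show that $\rho(p)^{-1}v_n\notin\Sh(v_n^{(2r)})$ for every prefix $p\ne1$ of
$w_n$. The Cayley graph of $\F$ is a tree and the steps of the walk are bounded. So $p$
lies within bounded word distance of some $w_j$ with $j\le n$. Then
$d(\rho(p)o,v_j)\le C_1$, where $C_1$ depends only on $\mu$ and $\rho$. Hence
\begin{equation}\label{eq:prefix}
|\rho(p)^{-1}v_n|\le d(v_j,v_n)+C_1=|v_n|+|v_j|-2(v_j|v_n)+C_1.
\end{equation}

By Lemma~\ref{lem:track}(a), almost surely there is $j_0>4(2r+C_1)/\ell$ such that for
all $n\ge j\ge j_0$,
\[
|v_j|\le\tfrac54\ell j,\qquad
(v_j|v_n)\ge\min\{(v_j|\xi),(v_n|\xi)\}\ge\tfrac34\ell j.
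\]
If $j\ge j_0$, then \eqref{eq:prefix} gives $|\rho(p)^{-1}v_n|<|v_n|-2r$, which is enough.

The remaining prefixes lie in a finite set which does not depend on $n$. Since $\eta$ has
no atoms and $\rho(p)$ fixes at most two ends, almost surely $\rho(p)^{-1}\xi\ne\xi$ for
all $p\ne1$. So for each of these prefixes $(\rho(p)^{-1}v_n\,|\,v_n)$ stays bounded,
while $|v_n|\to\infty$.
\end{proof}

Fix $s\in\mathcal{S}$. For $\tau\in G$, define $\rho^\tau$ by $\rho^\tau(s)=\tau\rho(s)$,
keeping the generators other than $s^{\pm1}$ unchanged.

\begin{lemma}\label{lem:turn}
Let $|v|>2r$ and $\tau\in H_v$. The clean words with endpoint $v$ are the same for $\rho$
and for $\rho^\tau$. If $w$ is such a word, then
\[
\rho^\tau(w)K_r=\begin{cases}\tau\rho(w)K_r&\text{if $w$ begins with $s$,}\\
\rho(w)K_r&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
Let $w$ be clean for $\rho$, with endpoint $v$. For $i\ge1$ the ball $B(u_i,r)$ is
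disjoint from $\Sh(v^{(r)})$, so $\tau$ fixes it pointwise. The map $\rho(s_i)$ takes
$B(u_i,r)$ to $B(u_{i-1},r)$. We compare it with $\rho^\tau(s_i)$ on $B(u_i,r)$.

If $s_i\ne s^{\pm1}$, the two maps are equal. If $s_i=s^{-1}$, then
$\rho^\tau(s_i)=\rho(s_i)\tau^{-1}$, and they agree on $B(u_i,r)$. If $s_i=s$ and
$i\ge2$, they agree on $B(u_i,r)$ because $\tau$ fixes $B(u_{i-1},r)$. The only case left
is $i=1$ and $s_1=s$, where the result is multiplied on the left by $\tau$.

This proves the formula. Since $\tau v=v$, the vertices $u_i$ are unchanged, so $w$ is
clean for $\rho^\tau$ with endpoint $v$. The converse follows on replacing $\tau$ by
$\tau^{-1}$.
\end{proof}

\subsection{Invariance of the law of the frame}
The image of $\rho$ is unbounded exactly when it contains a hyperbolic element, and this
is an open condition on $\rho$. So the set of such $\rho$ is a countable union of compact
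open sets of the form
\[
Q=\prod_{i=1}^dK_Rb_iK_R,\qquad b_i\in G,\ R\ge r+1.
\]
We fix one of them. Almost every point of $Q$ lies in $\Omega$. If $|v|\ge R+r$, then
$H_v\subset K_R$. Since $G$ is unimodular, for $\tau\in H_v$ the map
$\rho\mapsto\rho^\tau$ then preserves $Q$ and its Haar measure $d\rho$.

\begin{lemma}\label{lem:weighted}
For every $s\in\mathcal{S}$,
\[
\int_Q\E\bigl[\min(\alpha_n^s,1-\alpha_n^s)\,\delta_n\bigr]\,d\rho\to0.
\]
\end{lemma}

\begin{proof}
For a vertex $v$, define measures on the frames over $v$ by
\[
p_v^+(\varphi)=\Prb(\varphi_n=\varphi,\ E_n^s),\qquad
p_v^-(\varphi)=\Prb(\varphi_n=\varphi,\ (E_n^s)^c).
\]
Define $c_v^\pm\le p_v^\pm$ in the same way, with the extra requirement that $w_n$ be
clean. Write $\pi_v=\pi_{n,v}$, chosen uniform if $\Prb(v_n=v)=0$, and put
\[
e_v^\pm=\bigl\|\,c_v^\pm-\|c_v^\pm\|\,\pi_v\bigr\|,\qquad
\lambda_v=\min(\|c_v^+\|,\|c_v^-\|).
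\]
By \eqref{eq:pinsker},
\[
\sum_v(e_v^++e_v^-)\le\sqrt{2I(1_{E_n^s};\varphi_n\mid v_n)}
+2\,\Prb(w_n\text{ is not clean}).
\]
The left side is at most $2$. Lemmas~\ref{lem:letter}(a) and \ref{lem:clean}, with
bounded convergence, give
\begin{equation}\label{eq:errors}
\int_Q\sum_v(e_v^++e_v^-)\,d\rho\to0.
\end{equation}

Now fix $v$ with $|v|\ge R+r$, and drop it from the notation. Where $\lambda>0$, let
$b^\pm=c^\pm/\|c^\pm\|$. All expressions below which contain the factor $\lambda$ are read
as $0$ where $\lambda=0$. We have $\lambda\|b^\pm-\pi\|\le e^\pm$, and so
$\lambda\|b^+-b^-\|\le e^++e^-$.

By Lemma~\ref{lem:turn}, passing from $\rho$ to $\rho^\tau$ with $\tau\in H_v$ leaves
$\lambda$ and $b^-$ unchanged, and replaces $b^+$ by $\tau b^+$. Since this map preserves
$d\rho$,
\begin{align*}
\int_Q(e^++e^-)\,d\rho&\ge\int_Q\lambda\|b^+-b^-\|\,d\rho\\
&=\int_Q\int_{H_v}\lambda\|\tau b^+-b^-\|\,d\tau\,d\rho
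\ge\int_Q\lambda\|\overline{b^+}-b^-\|\,d\rho.
\end{align*}
The measure $\overline{b^+}$ is $H_v$-invariant, and averaging does not increase the norm.
Hence
\[
\lambda\|\pi-\bar\pi\|\le2\lambda\|\pi-\overline{b^+}\|
\le2e^-+2\lambda\|b^--\overline{b^+}\|.
\]
Combining the last two displays,
\begin{equation}\label{eq:key}
\int_Q\lambda_v\|\pi_v-\bar\pi_v\|\,d\rho\le4\int_Q(e_v^++e_v^-)\,d\rho.
\end{equation}

The expectation in the statement of the lemma equals
\[
\sum_v\min(\|p_v^+\|,\|p_v^-\|)\,\|\pi_v-\bar\pi_v\|.
\]
It exceeds $\sum_{|v|\ge R+r}\lambda_v\|\pi_v-\bar\pi_v\|$ by at most
\[
2\,\Prb(w_n\text{ is not clean})+2\,\Prb(|v_n|<R+r).
\]
This tends to $0$ for every $\rho\in\Omega$. So the lemma follows from \eqref{eq:errors}
and \eqref{eq:key}.
\end{proof}

Lemma~\ref{lem:weighted} says nothing where the position determines the first letter. We
deal with this by shifting time.

\begin{lemma}\label{lem:shift}
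For $\rho\in\Omega$ and $j\ge1$, we have
$\E\,|\delta_n-\delta_{n-j}\circ\sigma^j|\to0$.
\end{lemma}

\begin{proof}
Let $g=\rho(w_j)$ and $v'=g^{-1}v_n=v_{n-j}\circ\sigma^j$. The law of $\varphi_n$ given
$(\gamma_{\le j},v_n)$ is $g\pi_{n-j,v'}$. By Lemma~\ref{lem:entropy}(a) and
\eqref{eq:pinsker},
\[
\E\,\|g\pi_{n-j,v'}-\pi_{n,v_n}\|\to0.
\]
If $|v_n|>r+|go|$, then the geodesics from $v_n$ to $o$ and to $go$ share their first
$r+1$ edges. In that case $gH_{v'}g^{-1}=H_{v_n}$, and so
\[
|\delta_n-\delta_{n-j}\circ\sigma^j|\le2\,\|g\pi_{n-j,v'}-\pi_{n,v_n}\|.
\]
The probability of this case tends to $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Lemmas~\ref{lem:weighted} and \ref{lem:letter}(b), the sequence
$\int_Q\E[\Theta\,\delta_n]\,d\rho$ tends to $0$ on average. By Lemma~\ref{lem:shift} and
the invariance of $\Prb$ under $\sigma$, the same is true with $\Theta\circ\sigma^j$ in
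place of $\Theta$, for each $j$. It is therefore true for the bounded function
\[
\Theta^*=\sum_{j\ge0}2^{-j}\,\Theta\circ\sigma^j.
\]

Let $Q'$ be the set of $\rho\in Q\cap\Omega$ with $h_\partial<h$. It is measurable by
Lemma~\ref{lem:entropy}(c). For $\rho\in Q'$, Lemma~\ref{lem:letter}(c) and the
ergodicity of $\sigma$ show that $\Theta^*>0$ almost surely. For every $t>0$,
\[
\delta_n\le t^{-1}\Theta^*\delta_n+2\cdot1_{\{\Theta^*<t\}}.
\]
We integrate this over $Q'$ and over the walk, take Ces\`aro limits, and let $t\to0$. It
follows that $\int_{Q'}\Delta_n(r)\,d\rho$ tends to $0$ on average. By Fatou's lemma,
$\liminf_n\Delta_n(r)=0$ for almost every $\rho\in Q'$. There are only countably many
choices of $Q$ and $r$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Part (a) follows from Proposition~\ref{prop:dense} and Lemma~\ref{lem:reduce}. Part (b)
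follows from (a), Proposition~\ref{prop:bias} and Lemma~\ref{lem:reduce}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Almost every $\rho$ with unbounded image lies in $\Omega$, and then $\rho_*\mu$ is
admissible. Discard the null set of Proposition~\ref{prop:main}, which does not depend on
$\Lambda$. By Proposition~\ref{prop:criterion}, the conclusion of (a) holds whenever
$h_\partial<h$. Since $h_\partial\le\ell\log q$, this proves (a). Part (b) is a case of
Theorem~\ref{thm:dichotomy}(b).

If $h_\partial<\min(h,\ell\log q)$, then the stationary measure would be unique by what we
have just shown, and not unique by Theorem~\ref{thm:dichotomy}(b). This proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fail}]
A dense subgroup $\Gamma$ contains two hyperbolic elements $b_1,b_2$ with no common fixed
end. Let $\mu_1$ be uniform on $\{b_1^{\pm N},b_2^{\pm N}\}$. By the ping-pong argument,
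there is a constant $C_2$ such that, for large $N$, a reduced word of length $n$ in these
elements moves $o$ by at least $(N-C_2)n$. Hence $\ell(\mu_1)\ge(N-C_2)/2$. Fix $N$ so that
$\ell(\mu_1)\log q>\log4$.

Let $\mu_0$ be any symmetric finitely supported measure which generates $\Gamma$, and put
$\mu^t=(1-t)\mu_1+t\mu_0$. For $0<t<1$ this measure is symmetric and admissible, and it
generates $\Gamma$. As $t\to0$,
\[
h(\mu^t)\le H(\mu^t)\to\log4.
\]
By the uniqueness in Theorem~\ref{thm:standard}, the measure $\eta$ of $\mu^t$ converges
weakly to that of $\mu_1$. In the formula $\ell=\E l_1$, the integrand is a continuous
function of the independent pair $(\gamma_1,\xi\circ\sigma)$, and $\gamma_1$ ranges over a
fixed finite set. So $\ell(\mu^t)\to\ell(\mu_1)$.

Thus $h(\mu^t)<\ell(\mu^t)\log q$ for small $t$, and Theorem~\ref{thm:dichotomy}(b)
applies. Since $\Gamma$ is dense, no stationary measure other than $m_X$ is invariant.
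\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:both}]
We may assume that $\rho$ is injective, and that Theorem~\ref{thm:generic} holds for all
of the countably many measures $\mu$ with rational weights. Let $\Gamma=\rho(\F)$.

The group $\Gamma\cap K_0$ is dense in $K_0$, so it is a non-abelian free group. Choose
$c_1,c_2$ in it which freely generate a subgroup, and let $\mu_2$ be uniform on
$\{c_1^{\pm1},c_2^{\pm1}\}$. Let $\mu_1$ be as in the previous proof. Let $\mu_0$ be
uniform on a finite symmetric generating set of $\Gamma$ which contains the supports of
$\mu_1$ and $\mu_2$.

For small rational $t>0$, consider $\mu'=(1-t)\mu_2+t\mu_0$. Since $\mu_2$ is carried by
$K_0$, we have $\ell(\mu')=O(t)$. Convolution by $\mu_2$ has norm $\sqrt3/2$ on
$\ell^2(\Gamma)$, so convolution by $\mu'$ has norm at most $\kappa=(1-t)\sqrt3/2+t$.
Therefore
\[
H(w_n)\ge-\log\sum_{g\in\Gamma}\Prb(w_n=g)^2\ge-2n\log\kappa.
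\]
So $h(\mu')>\ell(\mu')\log q$ for small $t$, and the action is stiff for $\mu'$ by
Theorem~\ref{thm:generic}(a). By the previous proof, it is not stiff for
$(1-t)\mu_1+t\mu_0$ when $t$ is small. The two measures have the same support.
\end{proof}

\end{document}
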